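\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\IMG}{IMG}
\DeclareMathOperator{\SP}{sp}
\DeclareMathOperator{\JSP}{jsp}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\begin{document}

\title{Joint Spectra, Undecidability and Iterated Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which sets occur as rational affine sections of joint spectra of
iterated monodromy groups of postcritically finite polynomials: they are
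exactly the effectively closed sets. The section can be chosen to pass through
the unweighted Laplacian. It follows that no algorithm decides, for a given
postcritically finite polynomial, whether $1$ belongs to the spectrum of the
Laplacian on the Schreier graphs of its iterated monodromy group.
\end{abstract}

\maketitle

\section*{Introduction}

The spectral problem for a self-similar group asks for the spectrum of the
Markov operator, or equivalently of the Laplacian, on its Schreier graphs. The
main method goes back to Bartholdi and Grigorchuk~\cite{BG}. One puts variable
weights on the generators and considers the joint spectrum, that is, the set
of parameters at which the resulting operator fails to be invertible. A Schur
complement relates consecutive levels of the tree, and in good cases this
presents the joint spectrum as an invariant set of a rational map.

The method has given complete answers for the first Grigorchuk group, the
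lamplighter group, the Hanoi Towers group and several iterated monodromy
groups of polynomials; see~\cite{GN,GNS}. Dang, Grigorchuk and
Lyubich~\cite{DGL} explained the first three cases by the integrability of the
rational map. For the Basilica group $\IMG(z^2-1)$ the map is not integrable,
but the spectrum is now well understood through the work of Brzoska, George,
Jarvis, Rogers and Teplyaev~\cite{BGJRT} and of Bedford, Dang, Grigorchuk and
Lyubich~\cite{BDGL}. For $\IMG(z^2+\ii)$, Grigorchuk, Savchuk and
{\v S}uni\'c~\cite{GSS} found a rational map in three variables and raised the
problem of describing the shape of the joint spectrum.

These results concern one group at a time. They leave open what a joint
spectrum can look like in general, and whether some procedure solves the
spectral problem for all postcritically finite polynomials. This article
answers the first question for affine sections, and the second in the
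negative.

The complement of a joint spectrum can always be exhausted by an algorithm
that lists open balls. We prove that sections of joint spectra obey no other
restriction (Theorem~\ref{thm_main}). Every subset of $\R^k$ whose complement
can be exhausted in this way is, exactly, an affine section of the joint
spectrum of the iterated monodromy group of some polynomial. The Mandelbrot
set is one example. Another is a set of positive length with no computable
points. The polynomials we use are of the same kind as $z^2+\ii$: the critical
points are simple and strictly preperiodic, the generators are involutions,
and the Schreier graphs are trees with loops. The section passes through the
point where all weights are equal. Hence it is undecidable whether the number
$1$ lies in the spectrum of the ordinary Laplacian
(Theorem~\ref{thm_undec}).

Undecidable spectral questions are known in other settings. Cubitt,
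Perez-Garcia and Wolf~\cite{CPW} treated the spectral gap of quantum spin
systems, and Grabowski~\cite{Gra} treated kernels of group ring elements for
products of lamplighter groups; see also~\cite{FNT}. In those results the
computation is stored in the coefficients of the operator. Here the operator
has no coefficients to choose, and the polynomial has to carry the
computation.

The proof shows that the renormalization map can be prescribed. We first
describe polynomials by finite colored trees, using the kneading automata of
Nekrashevych~\cite{Nek}. We then do arithmetic with Schur complements of such
trees. Writing rational functions as Schur complements is a classical idea of
realization theory (see~\cite{HMV}). The difficulty here is that we must start
from an unweighted tree and never meet a singular block. The resulting
renormalization map consists of a nearly arbitrary dynamical system and one
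more coordinate, which either stays bounded below or collapses to zero. The
operator is singular in the first case and invertible in the second. Finally,
we let the dynamical system imitate a counter machine. This step follows the
approach of Koiran and Moore~\cite{KM} and of Gra\c{c}a and Zhong~\cite{GZ},
who simulate machines by analytic maps; the latter use error correction to
obtain a noncomputable basin of attraction.

\section{Iterated monodromy groups and joint spectra}

We refer to~\cite{Nek,GSS} for background. Let $f$ be a postcritically finite
polynomial of degree $d\geq2$, with postcritical set $P\subset\C$, and let
$t\in\C\setminus P$. The group $\pi_1(\C\setminus P,t)$ acts on the tree of
preimages of $t$, and its faithful quotient is $\IMG(f)$. Put $X=f^{-1}(t)$
and choose paths $l_v$ in $\C\setminus P$ from $t$ to the points $v\in X$.
They identify the tree of preimages with the tree $X^*$ of words over $X$, on
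which a loop $\gamma$ acts by
\begin{equation}\label{eqn_section}
\gamma(vw)=\gamma(v)\,\gamma|_v(w),\qquad
\gamma|_v=l_v\,\gamma_{[v]}\,l_{\gamma(v)}^{-1}.
\end{equation}
Here $\gamma_{[v]}$ is the lift of $\gamma$ that starts at $v$, and
$\gamma(v)$ is its endpoint. We call $f$ a \emph{Misiurewicz polynomial} if
all of its finite critical points are strictly preperiodic.

A \emph{star} is a union of arcs from $t$ to the points of $P$, disjoint
except at $t$. Each arc gives a loop that follows the arc, goes once
counterclockwise around its end, and returns. These loops form a
\emph{standard generating set} $S$ of $\IMG(f)$.

The group acts by unitary operators on $\HH=L_2(X^\omega)$, where the boundary
$X^\omega$ carries the uniform measure. We use the same letter for a group
element and for its operator. The \emph{Laplacian} is
\[
\Delta=\sum_{s\in S}\Bigl(1-\frac{s+s^{-1}}2\Bigr),
\]
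and $1-\Delta/|S|$ is the Markov operator. The set $\SP(\Delta)$ is the
closure of the union of the spectra of $\Delta$ on the Schreier graphs of the
levels $X^n$. It is also the spectrum of $\Delta$ on the Schreier graph of any
boundary orbit~\cite{BG}. If the generators are involutions, then $\Delta$ is
the usual combinatorial Laplacian of these graphs.

\begin{defin}
The \emph{joint spectrum} $\JSP(f,S)$ is the set of $(w,\lambda)\in\R^S\times
\R$ for which the operator $\sum_{s\in S}w_s(s+s^{-1})/2-\lambda$ is not
invertible on $\HH$. A \emph{rational section} of the joint spectrum is its
preimage under an injective affine map $\R^k\to\R^S\times\R$ with rational
coefficients.
\end{defin}

\begin{defin}
A set $E\subset\R^k$ is \emph{effectively closed} if its complement is the
union of a recursively enumerable family of open balls with rational centers
and radii.
\end{defin}

\begin{theorem}\label{thm_main}
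For a set $E\subset\R^k$, $k\geq1$, the following are equivalent.
\begin{enumerate}
\item[(i)] $E$ is effectively closed.
\item[(ii)] $E$ is a rational section of $\JSP(f,S)$ for some postcritically
finite polynomial $f$ and some standard generating set $S$.
\item[(iii)] There are a Misiurewicz polynomial $f$, a standard generating set
$S$ of $\IMG(f)$ consisting of involutions, and distinct
$b_1,c_1,\dots,b_k,c_k\in S$ such that
\[
E=\Bigl\{x\in\R^k: 1\in\SP\Bigl(\Delta+\sum_{i=1}^k x_i(c_i-b_i)\Bigr)\Bigr\}.
\]
\end{enumerate}
In \textup{(iii)} one can take $S\cup\{1\}$ to be the set of states of an
automaton that is computed from any program enumerating the complement
of~$E$.
\end{theorem}

\begin{theorem}\label{thm_undec}
There is no algorithm that takes as input an automaton whose nontrivial states
are standard generators of the iterated monodromy group of a Misiurewicz
polynomial, and decides whether $1\in\SP(\Delta)$.
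\end{theorem}

For $x\in(-1,1)^k$, let $\mu_x$ be the probability measure on $S$ with mass
$(1+x_i)/|S|$ at $b_i$, mass $(1-x_i)/|S|$ at $c_i$, and mass $1/|S|$ at every
other generator. The condition in (iii) says that $1-1/|S|$ belongs to the
spectrum of the Markov operator of $\mu_x$.

\section{Polynomials and colored trees}

\begin{defin}
Let $S$ be a linearly ordered finite set of at least three \emph{colors}. A
\emph{marked tree} consists of
\begin{itemize}
\item a finite tree $T$ with vertex set $X$ and root $o$;
\item a coloring of its edges by $S$ in which every color occurs and adjacent
edges have different colors;
\item pairwise distinct vertices $v_s$, $s\in S$, called \emph{ports};
\item for each $s\in S$, a color $\ell(s)$ that does not occur on the edges
at $v_s$.
\end{itemize}
Attach to each $v_s$ a half-edge of color $\ell(s)$, and draw the result in
the plane so that the colors around every vertex appear counterclockwise in
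the cyclic order of $S$. The marked tree is \emph{ordered} if a
counterclockwise tour around it meets the half-edges at the ports $v_s$ in the
cyclic order of their indices $s$.
\end{defin}

A marked tree defines a wreath recursion over the alphabet $X$. The generator
$s$ exchanges the ends of every edge of color $s$ and fixes all other letters.
The only nontrivial sections are
\begin{equation}\label{eqn_rec}
\ell(s)|_{v_s}=s,\qquad s\in S.
\end{equation}
The generators act on $X^*$ as distinct involutions. This is a kneading
automaton in the sense of~\cite[Chapter~6]{Nek}, and the next proposition is a
special case of the theory developed there. We include a direct proof.

\begin{prop}\label{prop_poly}
The wreath recursion of an ordered marked tree defines the iterated monodromy
group of a Misiurewicz polynomial, with $S$ as a standard generating set.
\end{prop}

\begin{proof}
Take a star $Y\subset\R^2$ with center $t$ and ends $p_s$, arranged
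counterclockwise in the order of $S$. Put $P=\{p_s:s\in S\}$, and let
$\gamma_s$ be the corresponding loops. The action of the generators on $X$ is
transitive, so it is the monodromy of a connected branched covering
$g\colon\Sigma\to\R^2$, branched over $P$. The preimage $g^{-1}(Y)$ is the
tree $T$ with a half-edge added at each vertex for each missing color. The
surface $\Sigma$ deformation retracts onto this tree, so it is a plane. The
critical points of $g$ are the midpoints of the edges of $T$.

Let $\hat p_s$ be the tip of the half-edge of color $\ell(s)$ at $v_s$. Thicken
the union of $T$ and these half-edges to a closed disc that has the points
$\hat p_s$ on its boundary and the rest of the union in its interior. Join $o$
to the points $\hat p_s$ by a star $\hat Y$ in this disc. Since the marked
tree is ordered, there is an orientation-preserving homeomorphism
$\phi\colon\R^2\to\Sigma$ that takes $Y$ to $\hat Y$ and $p_s$ to $\hat p_s$.
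Put $f_0=g\circ\phi$. This is a topological polynomial with postcritical set
$P$. We have $f_0(p_s)=p_{\ell(s)}$, and no point of $P$ is critical.

Identify $\Sigma$ with $\R^2$ by $\phi$, and choose the paths $l_v$ in $T$. The
lift of $\gamma_{s'}$ at $v$ follows the edge or half-edge of color $s'$ at
$v$. If this is the half-edge ending at $p_s$, the loop
in~\eqref{eqn_section} is $\gamma_s$. In all other cases the loop can be
deformed into $T$ without crossing $P$, so it is trivial. Thus
\eqref{eqn_rec} holds in the free group $\pi_1(\R^2\setminus P,t)$.

A postcritically finite topological polynomial is Thurston equivalent to a
complex polynomial if and only if it has no Levy cycle (\cite[\S5]{BFH},
\cite[Theorem~10.3.8]{Hub}). A Levy cycle would give a simple closed curve in
$\R^2\setminus P$, neither trivial nor peripheral, which is homotopic to a
degree one lift of itself under some iterate $f_0^n$. Let $w$ be a cyclically
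reduced word in the $\gamma_s$ representing this curve. Then the section of
$w$ at some word of length $n$ is conjugate to $w^{\pm1}$. Let $v$ be the
first letter of that word.

Each letter of $w$ contributes at most one letter to a section, so sections do
not increase length. Hence every letter of $w$ must contribute to $w|_v$. A
letter contributes at $v$ only if $v$ is a port $v_s$ and the letter is
$\gamma_{\ell(s)}^{\pm1}$, and such a letter fixes $v$. It follows that $w$ is
a power of $\gamma_{\ell(s)}$, which is a contradiction.

So $f_0$ is Thurston equivalent to a polynomial. Thurston equivalence
preserves critical orbits, stars, and the wreath
recursion~\cite[\S6.5]{Nek}.
\end{proof}

\section{Pendants and Schur complement}\label{sec_pendants}

If a block $D$ is invertible, then
$\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ is invertible
exactly when its Schur complement $A-BD^{-1}C$ is. We call the passage to the
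Schur complement \emph{elimination} of the indices of $D$. Eliminations can be
performed one after another.

Fix $k,r\geq1$. Our parameter space is the disjoint union
\[
\Omega=\Omega_0\sqcup\Omega_1,\qquad
\Omega_0=\{x\in\R^k\},\qquad \Omega_1=\{(z,y)\in\R\times\R^r\}.
\]
The part $\Omega_0$ will parametrize the operators in Theorem~\ref{thm_main},
and $\Omega_1$ their renormalizations. We write $(\varphi\mid\psi)$ for the
function equal to $\varphi$ on $\Omega_0$ and to $\psi$ on $\Omega_1$. We
extend $z$ to $\Omega$ by setting $z=1$ on $\Omega_0$.

We consider trees whose edges have \emph{types}. One type is called $a$. Each
of the others has a \emph{weight}, which is a function on $\Omega$:
\[
\begin{array}{l|l}
\text{type}&\text{weight}\\ \hline
+&(1\mid z)\\
-&(1\mid -z)\\
(j,\eps,\eta),\quad 1\leq j\leq r,\quad \eps,\eta=\pm1\quad
   &(1\mid \eps z(y_j+\eta)^2/4)\\
b_i,\quad 1\leq i\leq k&(1+x_i\mid 0)\\
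c_i,\quad 1\leq i\leq k&(1-x_i\mid 0)
\end{array}
\]
The types in the last three rows are called \emph{special}. The \emph{matrix}
of a tree is indexed by its vertices. It is the sum of the blocks
\begin{equation}\label{eqn_blocks}
\begin{pmatrix}0&-1\\-1&0\end{pmatrix}\ \text{for the $a$-edges},\qquad
\begin{pmatrix}w&-w\\-w&w\end{pmatrix}\ \text{for the edges of weight $w$}.
\end{equation}

\begin{defin}
A \emph{pendant} is a finite rooted tree with typed edges such that
\begin{itemize}
\item the root meets only edges of types $+$ and $-$;
\item every other vertex meets exactly one $a$-edge and at most one special
edge;
\item the block of the matrix indexed by the nonroot vertices is invertible at
every point of $\Omega$.
\end{itemize}
Its \emph{value} is the function on $\Omega$ obtained by eliminating the
nonroot vertices.
\end{defin}

Suppose we glue the root of a pendant of value $q$ to a vertex $v$ of another
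tree and eliminate the rest of the pendant. The effect is to add $q$ to the
diagonal entry at $v$. We say that $v$ is \emph{loaded} with $q$. In
particular, a sum of values is a value. Let $\A$ be the additive group of
functions $q$ such that both $q$ and $-q$ are values of pendants.

\begin{lemma}\label{lem_pendants}
The group $\A$ contains the following functions:
\begin{enumerate}
\item[(a)] $z$;
\item[(b)] $z^2q/(1-pq)$, whenever $p,q\in\A$ and $1-pq$ has no zeros;
\item[(c)] $z^4q_1^2q$, whenever $q_1,q\in\A$;
\item[(d)] $(\varphi\mid0)$, for every affine function $\varphi$ with rational
coefficients;
\item[(e)] $(0\mid z^3y_j)$, for $1\leq j\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an edge $uv$ of weight $w$ followed by an $a$-edge $vv'$. Suppose
that the total diagonal entries at $v$ and $v'$, loads included, are $p$ and
$q$, and that $1-pq$ has no zeros. The upper left entry of
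$\left(\begin{smallmatrix}p&-1\\-1&q\end{smallmatrix}\right)^{-1}$ is
$-q/(1-pq)$. So eliminating $v$ and $v'$ leaves at $u$ the entry
\begin{equation}\label{eqn_dimer}
w+\frac{w^2q}{1-pq}.
\end{equation}

(a) With no loads we have $q=0$, so $(1\mid z)$ and $(1\mid-z)$ are values.
Hence so is their sum $(2\mid0)$. Now take $w=(1\mid\pm z)$ and load $v$ with
$(1\mid\mp z)$, so that $p=(2\mid0)$. For $q=(2\mid0)$,
formula~\eqref{eqn_dimer} gives $(1/3\mid\pm z)$. Therefore $(2/3\mid0)$ is a
value. For $q=(2/3\mid0)$ the formula gives $(-1\mid\pm z)$. Thus both
$z=(1\mid z)$ and $(1\mid-z)$ belong to $\A$.

Note that the pendants just constructed for $z$ and $-z$ have a single edge at
the root, of type $+$ and $-$ respectively.

(b) Take $uv$ of type $+$. Load $u$ with $-z$, $v$ with $p-z$, and $v'$ with
$q$. By~\eqref{eqn_dimer} the value is $z^2q/(1-pq)$. Changing the signs of
$p$ and $q$ changes the sign of the value.

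When $p=0$ we call this construction a \emph{relay}, with \emph{far end} $v'$.
A relay multiplies the load at its far end by $z^2$.

(c) Take edges $uv$ and $v\bar v$ of type $+$, and $a$-edges $vv'$ and
$\bar v\bar v'$. Load $v$ with $-2z$, load $v'$ with $q_1$, and load each of
$u$ and $\bar v$ with $-z-z^2q_1$. Eliminating $v$ and $v'$ adds $z^2q_1$ to
the four entries indexed by $u$ and $\bar v$. The two diagonal entries become
$0$, and the two other entries become $z^2q_1$. Suppose that we now add $p$ to
the diagonal at $\bar v$ and $q$ to the diagonal at $\bar v'$. Then
eliminating $\bar v$ and $\bar v'$ leaves at $u$ the entry
\begin{equation}\label{eqn_amp}
z^4q_1^2\,q\,(1-pq)^{-1}.
\end{equation}
Taking $p=0$ proves (c). We call this construction an \emph{amplifier}, with
\emph{gain} $q_1$, \emph{bias} $p$ and \emph{far end} $\bar v'$.

(d) Apply (b) with $q=(1\mid\pm z)$ and $p=-q$. This gives
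$(1/2\mid\pm z^3/(1+z^2))$, and adding the two functions we get
$(1\mid0)\in\A$. Next, (b) with $q=(1\mid0)$ and $p=(1-n\mid0)$ gives
$(1/n\mid0)\in\A$ for all $n\geq1$.

Attach to the far end of a relay a special edge of weight $w$, followed by an
$a$-edge. By~\eqref{eqn_dimer}, the result is a pendant of value $z^2w$. The
types $b_i$ and $c_i$ give the values $(1\pm x_i\mid0)$, so
$(x_i\mid0)\in\A$. By (c) we have $(x_i/n^2\mid0)\in\A$ for all $n\geq 1$, and
(d) follows.

(e) The sum of the values $z^2w$ for the types $(j,\eps,1)$ and
$(j,-\eps,-1)$ is $(2\mid\eps z^3y_j)$. Now subtract $(2\mid0)$.
\end{proof}

Let $\A_1$ be the group of functions $\psi$ on $\Omega_1$ with
$(0\mid\psi)\in\A$. By (a) and (d) it contains $z$. By (d) again,
$(\varphi\mid\psi)\in\A$ whenever $\varphi$ is affine with rational
coefficients and $\psi\in\A_1$.

On $\Omega_1$ we will also use the coordinate $\xi=4z$. For a polynomial
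$Q\in\Z[y_1,\dots,y_r]$ of degree at most $6$ put
\[
\sigma(Q)=\frac1{1+\xi^{98}Q^2}.
\]

\begin{defin}
A function on $\Omega_1$ is \emph{admissible} if it is a polynomial with
coefficients in $\Z[1/2]$ in the coordinates $y_j$ and in functions of the
form $\sigma(Q)$.
\end{defin}

\begin{lemma}\label{lem_admissible}
If $\psi$ is admissible, then for all sufficiently large odd $m$,
\[
\frac{\xi^{2m-5}}{1+\xi^{2m}}\,\psi\in\A_1 .
\]
\end{lemma}

\begin{proof}
Let $\B$ be the ring of functions $\beta$ on $\Omega_1$ with
$\beta\A_1\subset\A_1$. By Lemma~\ref{lem_pendants} it contains $z^2$ and
$z^4q^2$ for $q\in\A_1$. By polarization it contains $2z^4qq'$ for
$q,q'\in\A_1$. Taking $q=z$ and $q'=z^3y_j$, we see that $\xi^8y_j\in\B$. We
also have $\xi^2/2=8z^2\in\B$. For $q\in\A_1$, the function $z^2q/(1+q^2)$
lies in $\A_1$ by part (b) of that lemma, and
\[
\frac{2z^6}{1+q^2}=2z^6-2z^4\cdot q\cdot\frac{z^2q}{1+q^2}.
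\]
Therefore
\begin{equation}\label{eqn_sigmoid}
\frac{\xi^6}{1+q^2}\in\B\qquad\text{for all }q\in\A_1.
\end{equation}

If $Q\in\Z[y]$ has degree at most $6$, then $\xi^{48}Q\in\B$, so
$\xi^{49}Q\in\A_1$. By~\eqref{eqn_sigmoid}, $\xi^6\sigma(Q)\in\B$. We conclude
that $\xi^{2n}\psi\in\B$ for all large $n$, and so $\xi^{2m-11}\psi\in\A_1$
for all large $m$. If $m$ is odd, then $\xi^m\in\A_1$, and it remains to
apply~\eqref{eqn_sigmoid} with $q=\xi^m$.
\end{proof}

\section{Renormalization}

Let $h,\Psi_1,\dots,\Psi_r$ be admissible functions, put
$\Psi=(\Psi_1,\dots,\Psi_r)$, and let $\iota\colon\R^k\to\R^r$ be an affine
map with rational coefficients. For an odd integer $m$ define
$F\colon\Omega\to\Omega_1$, using the coordinates $(\xi,y)$ on $\Omega_1$, by
\begin{equation}\label{eqn_F}
F(x)=\bigl(4,\iota(x)\bigr),\qquad
F(\xi,y)=\biggl(4\,h(\xi,y)^2\Bigl(\frac{\xi^{2m}}{1+\xi^{2m}}\Bigr)^{2},\
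\Psi(\xi,y)\biggr).
\end{equation}
We show in this section that $F$ is the renormalization map of a family of
operators on an iterated monodromy group.

Suppose that the colors of a marked tree are assigned types, and that each
type other than $+$ and $-$ is carried by exactly one color, which we denote
by the same symbol. Let $w_s$ be the weight of the type of $s$. For
$\omega\in\Omega$ put
\[
M(\omega)=-a+\sum_{s\neq a}w_s(\omega)(1-s),\qquad
\gamma(\omega)=\inf_{\psi\neq0}\frac{\|M(\omega)\psi\|}{\|\psi\|}.
\]
The operator $M(\omega)$ is self-adjoint, so it is invertible if and only if
$\gamma(\omega)>0$. For $x\in\Omega_0$ we have
\begin{equation}\label{eqn_Mx}
M(x)=\Delta-1+\sum_{i=1}^kx_i(c_i-b_i).
\end{equation}

\begin{theorem}\label{thm_renorm}
For every sufficiently large odd $m$ there is an ordered marked tree, with
types as above, such that for all $\omega\in\Omega$
\begin{enumerate}
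\item[(a)] $M(\omega)$ is invertible if and only if $M(F(\omega))$ is
invertible;
\item[(b)] $\gamma(F(\omega))\geq\sqrt{1+z(\omega)^2}\;\gamma(\omega)$.
\end{enumerate}
The lower bound on $m$ and the tree can be computed from the data
in~\eqref{eqn_F}.
\end{theorem}

\begin{proof}
\emph{The gains.} Put
\[
q=\Bigl(1\Bigm|4^5\,\frac{\xi^{2m-5}}{1+\xi^{2m}}\,h\Bigr).
\]
Then $z\circ F=z^{10}q^2$ on all of $\Omega$. For a color $s\neq a$ define a
sign $\eps_s$ and a function $q_s$, depending only on the type of $s$:
\[
\begin{array}{lll}
\eps_s=\pm1,&q_s=q&\text{for the types }\pm,\\
\eps_s=\eps,&q_s=q\,(y_j\circ F+\eta)/2\quad&\text{for the type }(j,\eps,\eta),\\
\eps_s=-1,\quad&q_s=0&\text{for the types }b_i,\ c_i.
\end{array}
\]
Each $q_s$ is affine with rational coefficients on $\Omega_0$. So by
Lemma~\ref{lem_admissible}, all $q_s$ belong to $\A$ when $m$ is large and
odd. From the table of weights we get
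\begin{equation}\label{eqn_gain}
w_s\circ F=\eps_s\,z^{10}q_s^2.
\end{equation}

\emph{The tree.} Let $n$ and $D$ be integers, to be chosen below. There will
be $D$ colors of type $+$ and $D$ colors of type $-$, so that
$|S|=1+2D+4r+2k$. Begin with an $a$-edge $oo'$ and add the following.
\begin{enumerate}
\item Attach a relay to $o'$ and load its far end with $-z$. This far end is
the port $v_a$, and $\ell(a)$ has type $+$.
\item Attach $n$ relays to $o$. We call their far ends \emph{hubs}.
\item For each color $s\neq a$, attach to a hub an amplifier with gain $q_s$,
using each hub at most $n$ times. Its far end is the port $v_s$. If
$\eps_s=-1$, the bias is $0$ and $\ell(s)$ has type $+$. If $\eps_s=1$, the
bias is $(1\mid0)$ and $\ell(s)$ has type $-$.
\item Attach one more relay to $o$, and load its far end $o''$ with $D$ copies
of $z$ and $D$ copies of $-z$. Load $o$ with the pendants of values
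$\pm(x_i\mid0)$ and $\pm(0\mid z^3y_j)$ from Lemma~\ref{lem_pendants}, for all
$i$, $j$ and both signs.
\end{enumerate}
The pendants in step (4) have total value zero. Their only purpose is to make
every color occur. In the resulting tree, every vertex meets exactly one
$a$-edge and at most one special edge.

The amplifier for $s$ depends only on the type of $s$. Hence there is an
integer $C\geq1$, independent of $n$ and $D$, such that all vertices other
than $o''$ have degree at most $Cn$. Put $D=Cn+1$ and take $n$ so large that
$n^2\geq|S|$. Then step (3) is possible.

Order $S$ so that $a$ comes first, and let $e_1<\dots<e_D$ be the colors of
type $+$. Give the color $e_i$ to the edge at $o$ that leads to the $i$th hub.
At each hub, give the color $e_j$ to the edge that leads to the far end of its
$j$th amplifier. Distribute the amplifiers so that the order of their indices
$s$ agrees with the lexicographic order of the pairs $(i,j)$.

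No vertex meets more than $D$ edges of one type, and each hub is reached from
$o$ through an $a$-edge. So the coloring extends, moving away from $o$, to a
coloring that respects types and gives different colors to adjacent edges. At
each port a color of the required type is left for $\ell(s)$. All colors of
types $\pm$ occur at $o''$, and all special colors occur in step (4). The
subtree spanned by the ports branches only at $o$ and at the hubs. Our choice
of colors at these vertices therefore makes the marked tree ordered.

\emph{The elimination.} Decompose $\HH$ into $|X|$ copies of itself according
to the first letter. By the wreath recursion, $M(\omega)$ becomes the matrix
of the tree given by~\eqref{eqn_blocks}, with the operator
$w_{\ell(s)}(1-s)$ added to the diagonal entry at each port $v_s$. The
computations for relays and amplifiers remain valid when the load at the far
end is an operator, provided that $1-pq$ in~\eqref{eqn_amp} is invertible.

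If $\eps_s=-1$, the amplifier for $s$ contributes $z^5q_s^2(1-s)$ to its hub.
If $\eps_s=1$ and $\omega\in\Omega_1$, the bias is $0$ and the load is
$-z(1-s)$, so the contribution is $-z^5q_s^2(1-s)$. If $\eps_s=1$ and
$\omega\in\Omega_0$, the bias is $1$ and the load is $1-s$. In this case
$1-(1-s)=s$ is invertible and $(1-s)s^{-1}=-(1-s)$. As $z=1$, the contribution
is again $-z^5q_s^2(1-s)$. In all cases it equals $-\eps_sz^5q_s^2(1-s)$.

The total load at $v_a$ is $z(1-a)-z=-za$. Each relay multiplies by $z^2$.
Hence the elimination of all vertices other than $o$ and $o'$ leaves
\[
\begin{pmatrix}N&-1\\-1&R\end{pmatrix},\qquad
N=-\sum_{s\neq a}\eps_s z^7q_s^2(1-s),\qquad R=-z^3a.
\]
The off-diagonal entries are invertible, so this matrix is invertible if and
only if $RN-1$ is. By~\eqref{eqn_gain},
\[
RN-1=a\,(-a-z^3N)=a\,M(F(\omega)).
\]
This proves (a).

For (b), take $\psi\in\HH$ and define $\varphi=(\varphi_v)_{v\in X}$ as
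follows. Put $\varphi_o=\psi$ and $\varphi_{o'}=N\psi$, and choose the other
components so that $M(\omega)\varphi$ vanishes at all eliminated vertices.
Then $M(\omega)\varphi$ also vanishes at $o$, and its component at $o'$ is
$(RN-1)\psi$. Hence $\|M(\omega)\varphi\|=\|M(F(\omega))\psi\|$. If $u$ is a
hub, the equation at the vertex between $o$ and $u$ reads
$-z\varphi_o-\varphi_u=0$. So $\|\varphi\|^2\geq(1+z^2)\|\psi\|^2$, and (b)
follows.

Every construction in this proof and in Section~\ref{sec_pendants} is
explicit, which gives the last assertion.
\end{proof}

From now on, $|\cdot|$ denotes the maximum norm of a vector.

\begin{cor}\label{cor_dichotomy}
Let $x\in\Omega_0$, and write $F^{n+1}(x)=(\xi_n,y^{(n)})$ for $n\geq0$.
\begin{enumerate}
\item[(a)] If $\xi_n\geq2$ for all $n$, then $M(x)$ is not invertible.
\item[(b)] If $\xi_n(1+|y^{(n)}|)^2\to0$, then $M(x)$ is invertible.
\end{enumerate}
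\end{cor}

\begin{proof}
Every $M(\omega)$ takes the constant function $1$ to $-1$, so $\gamma\leq1$ on
$\Omega$. In case (a) we have $z\geq1/2$ along the orbit, and
Theorem~\ref{thm_renorm}(b) gives $\gamma(x)\leq(5/4)^{-n/2}$ for all $n$. In
case (b) all weights tend to zero along the orbit. Then $M(F^n(x))$ converges
in norm to the invertible operator $-a$, and Theorem~\ref{thm_renorm}(a)
applies.
\end{proof}

\section{Counter machines}

In this section we prove that (i) implies (iii) in Theorem~\ref{thm_main}. Let
$E\subset\R^k$ be effectively closed. Let $\mathcal R$ be the set of triples
$(j,p_0,p)\in\Z\times\Z\times\Z^k$ with $j\geq0$ and $p_0\geq1$ such that the
cube
\begin{equation}\label{eqn_cube}
\bigl\{x\in\R^k: |p_0x-p|\leq2^{j+3}+|p|/p_0\bigr\}
\end{equation}
is disjoint from $E$. Such a cube is covered by finitely many of the balls
that make up the complement of $E$, so $\mathcal R$ is recursively enumerable.

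We use the following kind of machine. It has finitely many states,
nonnegative integer \emph{counters} $\nu_1,\dots,\nu_l$, and integer
\emph{registers} $j,p_0,\dots,p_k$. A \emph{situation} is a pair
$\alpha=(u,\kappa)$, where $u$ is a state and $\kappa\in\{0,1\}^l$ records
which counters are nonzero. The current situation determines the next state,
together with increments in $\{-1,0,1\}$ of all counters and registers. We
denote these increments by $\delta(\alpha,\nu_i)$, $\delta(\alpha,j)$ and
$\delta(\alpha,p_i)$. A zero counter is never decreased.

The machine starts in a state $u_0$, with all counters and registers equal to
zero, and runs forever. Whenever it is in a distinguished state $u_*$, it
\emph{outputs} the contents of its registers. Counter machines simulate Turing
machines effectively~\cite{Min}. So we can construct a machine whose set of
outputs is $\mathcal R$.

We now choose the data in~\eqref{eqn_F}. The coordinates of $y$ are
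\[
K,\quad\tau,\quad B_u\ (u\text{ a state}),\quad V_1,\dots,V_l,\quad W,\quad
U_0,\dots,U_k,\quad x_1,\dots,x_k.
\]
Along the orbit, $K=1/\tau$ will be a rapidly growing precision parameter,
and $B_u$ will be close to the indicator of the state $u$. The counters and
registers will be stored as $V_i\approx K^{\nu_i}$, $W\approx2^{-j}$ and
$U_i\approx p_i$.

Let $\theta$ be the third iterate of the polynomial $3t^2-2t^3$. It maps
$[0,1]$ to itself, and on this interval
\begin{equation}\label{eqn_theta}
\theta(t)\leq3^7t^8,\qquad \theta(1-t)=1-\theta(t).
\end{equation}
For a situation $\alpha=(u,\kappa)$ put
\[
Z_{i,0}=\sigma(\tau V_i^2),\qquad Z_{i,1}=1-Z_{i,0},\qquad
G_\alpha=\theta\Bigl(B_u\prod_{i=1}^lZ_{i,\kappa_i}\Bigr).
\]
Define the map $\Psi$, with primes denoting the new coordinates, by
\begin{gather*}
K'=K^2,\qquad \tau'=\tau^2,\qquad x_i'=x_i,\\
B_u'=1-\prod_{\alpha\text{ leads to }u}(1-G_\alpha),\qquad
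V_i'=V_i^2\sum_\alpha G_\alpha K^{2\delta(\alpha,\nu_i)},\\
W'=W\sum_\alpha G_\alpha2^{-\delta(\alpha,j)},\qquad
U_i'=U_i+\sum_\alpha G_\alpha\,\delta(\alpha,p_i),
\end{gather*}
where $K^{-2}$ stands for $\tau^2$. Put
\[
h=1-B_{u_*}\,\sigma(Q),\qquad Q=W^2\sum_{i=1}^k(U_0x_i-U_i)^2 .
\]
All these functions are admissible. Finally, for a large integer $K_0$, let
$\iota(x)$ be the point whose last $k$ coordinates are $x$ and where
\[
K=K_0,\quad \tau=1/K_0,\quad B_{u_0}=1,\quad B_u=0\ (u\neq u_0),\quad
V_i=W=1,\quad U_i=0.
\]

Fix $x\in\R^k$ and let $(\xi_n,y^{(n)})=F^{n+1}(x)$, which we call the point at
time $n$. At that time $K=K_0^{2^n}$ and $\tau=1/K$. By induction, $B_u$,
$G_\alpha$ and $h$ lie in $[0,1]$ at all times. In particular
$0\leq\xi_n\leq4$.

\begin{lemma}\label{lem_sim}
One can compute from the machine an integer $K_0\geq10$ with the following
property, for all $m$ and $x$. Suppose that $\xi_0,\dots,\xi_{n-1}\geq1/2$, and
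that after $n$ steps the machine has state $u$, counters $\nu_i$ and registers
$j,p_i$. Then at time $n$
\begin{gather}
B_u\geq1-\tau,\qquad B_{u'}\leq\tau\quad(u'\neq u),\label{eqn_bits}\\
\Bigl|\frac{\log V_i}{\log K}-\nu_i\Bigr|\leq\frac18,\qquad
|\log_2W+j|\leq\frac18,\qquad |U_i-p_i|\leq\frac18.\label{eqn_errors}
\end{gather}
\end{lemma}

\begin{proof}
We use induction on $n$. All constants in $O(\cdot)$ depend only on the
machine and are computable. At time $0$ there are no errors. Suppose that
\eqref{eqn_bits} and \eqref{eqn_errors} hold at some time when $\xi\geq1/2$,
so that $2^{-98}\leq\xi^{98}\leq2^{196}$.

If $\nu_i=0$, then $\tau V_i^2\leq K^{-3/4}$. Otherwise
$\tau V_i^2\geq K^{3/4}$. So if $K_0\geq2^{392}$, then $Z_{i,0}$ is within
$\tau$ of $1$ in the first case and within $\tau$ of $0$ in the second. The
argument of $\theta$ in $G_\alpha$ is therefore within $(l+1)\tau$ of $1$ for
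the current situation $\alpha=\alpha_0$, and within $\tau$ of $0$ for all
other situations. By~\eqref{eqn_theta},
\[
G_{\alpha_0}=1-O(\tau^8),\qquad G_\alpha=O(\tau^8)\quad(\alpha\neq\alpha_0).
\]
For large $K_0$ this gives~\eqref{eqn_bits} at the next time, when the
permitted error is $\tau^2$. It also gives
\begin{gather*}
V_i'=V_i^2K^{2\delta(\alpha_0,\nu_i)}\bigl(1+O(\tau^4)\bigr),\qquad
W'=W\,2^{-\delta(\alpha_0,j)}\bigl(1+O(\tau^8)\bigr),\\
U_i'=U_i+\delta(\alpha_0,p_i)+O(\tau^8).
\end{gather*}
Since $K'=K^2$, each error in~\eqref{eqn_errors} grows by $O(\tau^4)$ in this
step. The sum of these increments over all steps is $O(K_0^{-4})$, which is
less than $1/8$ for large $K_0$.
\end{proof}

Fix such a $K_0$. The functions $\sigma(\cdot)$ take values in $(0,1]$, so we
can compute an integer $L$ with
\begin{equation}\label{eqn_growth}
2+|\Psi(\xi,y)|\leq(2+|y|)^L\qquad\text{for all }(\xi,y).
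\end{equation}
Choose an odd $m\geq3$ that satisfies $4m-2>L$ and is large enough for
Theorem~\ref{thm_renorm}, and take the tree given by that theorem.

\begin{prop}\label{prop_E}
The operator $M(x)$ is invertible if and only if $x\notin E$.
\end{prop}

\begin{proof}
Let $x\in E$. We show by induction that $\xi_n\geq2$ for all $n$, starting
from $\xi_0=4$. It is enough to check that $h\geq9/10$ at time $n$, because
then
\[
\xi_{n+1}\geq4\,(9/10)^2\,(64/65)^2>2 .
\]
If the machine is not in the state $u_*$, this follows from~\eqref{eqn_bits}.
Otherwise its registers contain a triple $(j,p_0,p)\in\mathcal R$. Put
$U=(U_1,\dots,U_k)$ and $\rho=|p_0x-p|$, and suppose that $W|U_0x-U|<2$. Then
by~\eqref{eqn_errors},
\[
\rho\leq2^{j+2}+\frac{|x|+1}8\leq2^{j+2}+\frac{|p|/p_0+\rho+1}8 .
\]
This places $x$ in the cube~\eqref{eqn_cube}, which is impossible. Hence
$Q\geq4$, so $\sigma(Q)\leq1/17$ and $h\geq9/10$. By
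Corollary~\ref{cor_dichotomy}(a), $M(x)$ is not invertible.

Now let $x\notin E$. We first show that $\xi_n<1/2$ for some $n$. Suppose not,
so that Lemma~\ref{lem_sim} applies at all times. Choose $j\geq0$ with
$4^{1-j}k(|x|+1)^2\leq2^{-100}$. For $p_0\geq1$, let $p$ be an integer point
nearest to $p_0x$. As $p_0\to\infty$ the cubes~\eqref{eqn_cube} shrink to $x$,
so $(j,p_0,p)\in\mathcal R$ for some $p_0$. At a time when the machine outputs
this triple,
\[
|U_0x-U|\leq|x|+1,\qquad W\leq2^{1-j}.
\]
Hence $Q\leq2^{-100}$ and $\xi^{98}Q^2\leq1/16$. It follows that
$h\leq1-\frac9{10}\cdot\frac{16}{17}<\frac14$. So $\xi<1/4$ at the next time,
a contradiction.

Once $\xi_n<1/2$, we have $\xi_{n+1}\leq4\xi_n^{4m}\leq\xi_n^{4m-2}$, because
$0\leq h\leq1$ at all times. Together with~\eqref{eqn_growth} this gives, for
all $i\geq0$,
\[
\xi_{n+i}\leq2^{-(4m-2)^i},\qquad
2+|y^{(n+i)}|\leq\bigl(2+|y^{(n)}|\bigr)^{L^i}.
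\]
Since $4m-2>L$, Corollary~\ref{cor_dichotomy}(b) shows that $M(x)$ is
invertible.
\end{proof}

Propositions~\ref{prop_poly} and~\ref{prop_E}, together
with~\eqref{eqn_Mx}, show that (i) implies (iii). The machine, the integers
$K_0$ and $m$, and the tree were all obtained effectively from a program
enumerating the complement of $E$. This proves the last assertion of
Theorem~\ref{thm_main}.

\section{Spectral properties and computability}

In Theorem~\ref{thm_main} it is clear that (iii) implies (ii). The remaining
implication rests on the fact that invertibility can be certified from
finitely many local pieces of the Schreier graphs. Results of this kind for
general operators of finite local complexity are proved in~\cite{HMT}. In our
setting there is a short argument.

\begin{prop}\label{prop_closed}
For every postcritically finite polynomial $f$ and standard generating set
$S$, all rational sections of $\JSP(f,S)$ are effectively closed.
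\end{prop}

\begin{proof}
The group $\IMG(f)$ is contracting~\cite[\S6.4]{Nek}. This has two standard
consequences~\cite[\S2.11]{Nek}. First, the generators are states of a finite
automaton. Second, there are a constant $C$ and a finite set $\mathcal N$ such
that, for $R\geq2$, every element of length at most $R$ has all its sections
at depth $\lceil C\log R\rceil$ in $\mathcal N$. So a ball of radius $R$ in the
Schreier graph of any level has at most
$|\mathcal N|\,d^{\lceil C\log R\rceil}$ vertices, a bound polynomial in $R$.

For a self-adjoint element $B$ of the real group ring, let $\beta(B)$ be the
supremum, over all levels, of the $\ell^1$-norms of the rows of its matrix.
The Schur test gives $\|B\|\leq\beta(B)$. If each row has at most $J$ nonzero
entries, the Cauchy--Schwarz inequality gives $\beta(B)\leq\sqrt J\,\|B\|$.

Let $A(x)$ be the affine family of operators that defines the section. We
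claim that $A(x)$ is invertible if and only if
\begin{equation}\label{eqn_cert}
\beta\bigl((1-cA(x)^2)^n\bigr)<1
\end{equation}
for some rational $c>0$ and some $n\geq1$. Indeed, \eqref{eqn_cert} implies
$\|1-cA(x)^2\|<1$, so $A(x)$ is invertible. Conversely, if $A(x)$ is
invertible, then $\|1-cA(x)^2\|<1$ for small $c>0$. By the polynomial bound on
balls, the left side of~\eqref{eqn_cert} then tends to $0$ as $n\to\infty$.

The $\ell^1$-norm of the row at a word $v$ depends only on the coefficients of
the operator and on which pairs $g,g'$ of group words of length at most $2n$
satisfy $g(v)=g'(v)$. All such patterns of coincidences can be listed. They
are produced by a finite automaton that reads $v$ and remembers the current
pattern together with the sections of these group words. So the left side
of~\eqref{eqn_cert} is a maximum of finitely many sums of absolute values of
rational polynomials in $x$, which can be computed from $c$ and $n$.

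The complement of the section is thus the union of a computable sequence of
open semialgebraic sets. It remains to list the rational balls contained in
each of them.
\end{proof}

This completes the proof of Theorem~\ref{thm_main}.

\begin{proof}[Proof of Theorem~\ref{thm_undec}]
Given a Turing machine, consider the program that runs it and, if it halts,
lists all rational intervals. This program enumerates the complement of a set
$E\subset\R$, which is empty if the machine halts and is all of $\R$
otherwise. Compute the automaton of Theorem~\ref{thm_main} and put $x=0$. Then
$1\in\SP(\Delta)$ if and only if the machine does not halt.
\end{proof}

\begin{cor}
\begin{enumerate}
\item[(a)] For every $k$ there is a single Misiurewicz polynomial, with a
standard generating set, whose joint spectrum has every effectively closed
subset of $\R^k$ as a rational section. For $k=2$ these include the Mandelbrot
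set.
\item[(b)] There is a Misiurewicz polynomial, with a family of probability
measures $\mu_x$, $x\in(-1,1)$, on a standard generating set $S$ as in
Section~1, with the following property. The number $1-1/|S|$ lies in the
spectrum of the Markov operator of $\mu_x$ for a set of $x$ of positive
measure, but for no computable $x$.
\item[(c)] There is no computable function $g$ with positive rational values
such that, for every ordered marked tree with $d$ vertices, the distance from
$1$ to $\SP(\Delta)$ is either $0$ or at least $g(d)$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Let $E_e\subset\R^k$ be the effectively closed set defined by the $e$th
program. The set $\bigcup_{e\geq0}\{e\}\times E_e\subset\R^{k+1}$ is
effectively closed. Apply Theorem~\ref{thm_main} to it, and then fix the first
coordinate. The Mandelbrot set is effectively closed, since its complement is
the set of $c$ for which some iterate of $0$ under $z^2+c$ has modulus greater
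than $2$.

(b) There is an effectively closed subset of $[0,1/2]$ of positive measure
that contains no computable number~\cite{KL}. Apply Theorem~\ref{thm_main}
to it.

(c) Suppose that $g$ exists. Given a tree, search simultaneously for a
certificate~\eqref{eqn_cert} for $A=\Delta-1$, and for a level on which
$\Delta$ has an eigenvalue at distance less than $g(d)$ from $1$. The first
search succeeds exactly when $1\notin\SP(\Delta)$, and the second exactly when
$1\in\SP(\Delta)$. Applied to the trees in the proof of
Theorem~\ref{thm_undec}, this would solve the halting problem.
\end{proof}

The polynomials constructed here have very large degree, and our results do
not describe the spectrum of any particular quadratic polynomial such as
$z^2+\ii$. We do not know whether Theorem~\ref{thm_undec} remains true for
quadratic polynomials.

\end{document}
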